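\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\calX}{{\cal X}}
\newcommand{\calC}{{\cal C}}
\newcommand{\calB}{{\cal B}}
\newcommand{\calE}{{\cal E}}
\newcommand{\E}{{\bf E}}
\newcommand{\dd}{\,{\rm d}}

\allowdisplaybreaks

\begin{document}

\title{On the Zero--Rate Threshold of Codes for Worst--Case Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that codes of positive rate over an alphabet of size $K$ cannot correct a fraction of worst--case deletions larger than $1-2/(K+K^{2/3})$. Together with the codes of Bukh, Guruswami and H{\aa}stad, which approach $1-2/(K+K^{1/2})$, this shows that the threshold is $1-(2+o(1))/K$. The constant had been known only to lie between $1$ and $2$. For binary codes, the upper bound drops from $1/2-10^{-40}$ to $0.4425$, against an achievable $0.4142$. The proof rests on an exact formula for the threshold in terms of stationary ergodic sources.
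\end{abstract}

\section{Introduction}

Codes that correct deletions go back to the 1960s. Levenshtein \cite{Lev66} showed that a code corrects a given number of deletions if and only if it corrects the same total number of insertions and deletions, and Ullman \cite{Ullman67} studied the rates of such codes when the number of errors is proportional to the block length. In 1999, Schulman and Zuckerman \cite{SZ99} constructed efficient codes of positive rate for this regime. A basic question is how large the fraction of deletions can be before the rate is forced to vanish. For substitution errors, the answer is given by the Plotkin bound \cite{Plotkin60}. For deletions, it is unknown for every alphabet size $K\ge2$; see the survey \cite{CR21}.

On the achievability side, random codes correct a fraction of about $0.17$ in the binary case \cite{KMTU11}, and $1-\Theta(1/\sqrt K)$ in general. In 2017, Bukh, Guruswami and H{\aa}stad \cite{BGH17} constructed codes of positive rate for every fraction below $1-2/(K+\sqrt K)$, which is $\sqrt2-1$ for $K=2$. On the converse side, nothing better than the elementary bound $1-1/K$ was available until 2021, when Guruswami, He and Li \cite{GHL23} proved that the binary threshold is at most $1/2-10^{-40}$. Restriction to two frequent letters yields a similarly small gain for larger $K$. To the best of our knowledge, these are the strongest bounds to date. They leave the fraction of symbols that must survive undetermined by a factor that tends to $2$ as $K$ grows. With list decoding, on the other hand, $1-1/K$ is known to be achievable \cite{GHS20}.

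The present work concerns the converse side, and it has a parallel in the theory of zero--rate error exponents. For channels whose state is driven by the input, Merhav \cite{Merhav15} extended the zero--rate argument of Shannon, Gallager and Berlekamp \cite{SGB67} as follows. Codewords are grouped by the statistics of their sliding windows. Within one group, the average distance between codewords is controlled by a quadratic form, which is the expected distance between two independent copies of a stationary process. Random selection and expurgation then provide the direct part. A similar quadratic form arises for deletions, with the length of the longest common subsequence in place of the Bhattacharyya distance. Since no finite state describes an alignment of two words, the windows must be arbitrarily long, and their statistics must be matched locally along the block. The outcome is an exact formula for the threshold as an optimization over stationary ergodic sources.

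This formula is not single--letter, and a further step is needed to extract a number from it. We take three independent copies of the source, attach a potential function to each of the three pairs, and integrate the Jacobian determinant of the three potentials. The integral is fixed by boundary values, while the integrand dominates the density of cyclic triangles in certain tournaments.

Our main result is the bound $1-2/(K+K^{2/3})$, valid for every $K\ge2$. It settles the asymptotic behavior of the threshold for large alphabets, where the codes of \cite{BGH17} turn out to be optimal to first order. In the binary case, it removes two thirds of the gap between the known bounds. The exact threshold for a fixed $K$ remains open.

\section{Preliminaries}

Let $\calX$ be an alphabet of size $K\ge2$. For a word $x$, we write $x_i^j=(x_i,\ldots,x_j)$, and we write $x_I$ for the restriction of $x$ to an interval $I$. We also use $[t]_+=\max\{t,0\}$. Let $\ell(x,y)$ be the length of a longest common subsequence of $x$ and $y$. This function is superadditive under concatenation, and it changes by at most one when a letter is added to either word.

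A code $\calC\subseteq\calX^n$ corrects $\lfloor\delta n\rfloor$ deletions if and only if
\begin{equation}
\label{code}
\ell(x,y)<(1-\delta)n\qquad\mbox{for all distinct }x,y\in\calC.
\end{equation}
Let $M(n,\delta)$ be the largest size of such a code, and define
\begin{eqnarray}
\delta^+(K)&=&\sup\Big\{\delta:~\limsup_{n\to\infty}\frac{\ln M(n,\delta)}{n}>0\Big\},\\
\delta^-(K)&=&\sup\Big\{\delta:~\liminf_{n\to\infty}\frac{\ln M(n,\delta)}{n}>0\Big\}.
\end{eqnarray}

Among any $K+1$ words, two share a most frequent letter, and hence $\delta^+(K)\le1-1/K$. One might hope to do better by averaging over a larger, fixed number of codewords, as in the Plotkin bound. This cannot work, because any fixed number of periodic words with widely separated run lengths have pairwise $\ell(x,y)=n/K+o(n)$ \cite{BM14}. We will therefore use the size of the code to find codewords that are statistically alike.

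By a {\it source}, we mean a stationary ergodic probability measure $\mu$ on $\calX^{\mathbb Z}$. Let $X$ and $Y$ be independent, each with law $\mu$, and define
\begin{equation}
\label{gamma}
\gamma(\mu)=\lim_{L\to\infty}\frac{\E\,\ell(X_1^L,Y_1^L)}{L},\qquad\gamma_K=\inf_\mu\gamma(\mu),
\end{equation}
where the infimum is over all sources. By superadditivity, the limit exists and equals the supremum over $L$. For the uniform memoryless source, $\gamma(\mu)$ is the constant of Chv\'atal and Sankoff \cite{CS75}. Let $p_c=\mu(X_1=c)$. Matching only the letter $c$ and applying the ergodic theorem, we get
\begin{equation}
\label{trivial}
\max_{c\in\calX}p_c\le\gamma(\mu)\le1.
\end{equation}

We will also need to compare subwords of unequal lengths. For $a\ge0$ and $u,v\in\calX^L$, define the {\it excess}
\begin{equation}
\Delta_a(u,v)=\max_{I,J}\big[\ell(u_I,v_J)-a(|I|+|J|)\big],
\end{equation}
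where $I$ and $J$ range over the subintervals of $\{1,\ldots,L\}$, including the empty one. Thus $\Delta_a\ge0$. This is a version of the notion of {\it span} from \cite{BGH17}. The following lemma is proved in the Appendix.

\begin{lemma}
\label{excess}
For every source $\mu$ and for $a=\gamma(\mu)/2$,
$$\lim_{L\to\infty}\frac{\E\,\Delta_a(X_1^L,Y_1^L)}{L}=0.$$
\end{lemma}

Besides the pointwise ergodic theorem, we rely on two standard results. The first is the ergodic decomposition \cite{Gray09}: every stationary probability measure on $\calX^{\mathbb Z}$ is a mixture of sources. The second is Kingman's theorem \cite{Kingman68}, in the following form. If $\tau$ preserves a probability measure, and the random variables $Z_N$ satisfy $0\le Z_N\le CN$ and $Z_{N+N'}\ge Z_N+Z_{N'}\circ\tau^N$, then $Z_N/N$ converges almost surely and in $L^1$.

\section{Main Result}

Before stating the theorem, we record two analytic facts. The first is an instance of the classical principle that the integral of a Jacobian determinant depends only on boundary values (see, e.g., \cite{Ball77}). For functions $f(s,t)$, $g(t,r)$ and $h(r,s)$ on $[0,1]^2$, with subscripts denoting partial derivatives, let
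\begin{equation}
\label{jac}
{\cal J}(f,g,h)=\int_{[0,1]^3}\big(f_sg_th_r+f_tg_rh_s\big)\dd s\dd t\dd r.
\end{equation}
The integrand is the Jacobian determinant of the map $(s,t,r)\mapsto(f,g,h)$. What matters for us is that its two terms have the same sign.

\begin{lemma}
\label{jacobian}
Let $0\le a\le1$. Let $f,g,h$ be Lipschitz functions on $[0,1]^2$ whose partial derivatives are at most $1$ in absolute value. Suppose that their uniform distances from the function $(s,t)\mapsto a(s+t)$ are at most $\epsilon_1,\epsilon_2,\epsilon_3$, respectively. Then
$$|{\cal J}(f,g,h)-2a^3|\le6(\epsilon_1+\epsilon_2+\epsilon_3).$$
\end{lemma}

The second fact says that a tournament with small degrees has many cyclic triangles. It combines the triangle count of Kendall and Babington Smith \cite{KB40} with Landau's condition on scores \cite{Landau53}.

\begin{lemma}
\label{tournament}
Let $S$ be a measure space of total mass $p\le1$, and let $a$ satisfy $p\le2a$. Let $T:S^2\to[0,1]$ be measurable, with $T(\omega,\omega')+T(\omega',\omega)=1$ almost everywhere, and put $d(\omega')=\int_ST(\omega,\omega')\dd\omega$. Then
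$$\int_{S^3}T(\omega_1,\omega_2)T(\omega_2,\omega_3)T(\omega_3,\omega_1)\dd\omega_1\dd\omega_2\dd\omega_3\ \ge\ [p-a]_+^3-\frac32\int_S[d(\omega)-a]_+\dd\omega.$$
\end{lemma}

Both lemmas are proved in the Appendix. Our main theorem is the following.

\begin{theorem}
\label{main}
For every $K\ge2$,
\begin{equation}
\label{formula}
\delta^-(K)=\delta^+(K)=1-\gamma_K.
\end{equation}
For every source $\mu$, the number $a=\gamma(\mu)/2$ satisfies
\begin{equation}
\label{cubic}
\sum_{c\in\calX}[p_c-a]_+^3\le a^3.
\end{equation}
Consequently, the common value $\delta^*(K)$ in (\ref{formula}) satisfies
\begin{equation}
\label{bound}
\delta^*(K)\le1-\frac{2}{K+K^{2/3}}.
\end{equation}
\end{theorem}

\noindent{\it Proof.}
We first prove the direct part, $\delta^-(K)\ge1-\gamma_K$, and then the converse part, $\delta^+(K)\le1-\gamma_K$. The last part of the proof establishes (\ref{cubic}) and (\ref{bound}). The bound (\ref{bound}) on $\delta^+(K)$ does not depend on the direct part.

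\medskip
\noindent{\bf The direct part.}
The construction is a random version of the concatenation used in \cite{BGH17}. Fix a source $\mu$ with $\gamma(\mu)=2a<1$, and let $\eta>0$ satisfy $2a+5\eta<1$. Choose $\pi\in(0,1)$ with $4\pi^\eta\le e^{-1}$. By Lemma \ref{excess} and Markov's inequality, there is an $L$ such that
$$\Pr\{\Delta_a(X_1^L,Y_1^L)>\eta L\}\le\pi.$$
Let $N=\lfloor n/L\rfloor$. A random codeword consists of $N$ independent blocks, each distributed as $X_1^L$, followed by $n-NL$ copies of a fixed letter.

Consider two independent codewords. Call a cell $(i,j)\in\{1,\ldots,N\}^2$ {\it bad} if the excess of block $i$ of the first codeword and block $j$ of the second is larger than $\eta L$. Let $\calB$ be the event that some $\lceil\eta N\rceil$ bad cells form a sequence that is strictly increasing in both coordinates. Such a sequence is determined by its set of rows and its set of columns, and its cells are bad independently of one another. Hence
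\begin{equation}
\Pr(\calB)\le4^N\pi^{\eta N}\le e^{-N}.
\end{equation}

Suppose that $\calB$ does not occur, and take a longest common subsequence of the two prefixes of length $NL$. Each matched pair of positions lies in a cell. The occupied cells form a chain in the product order, so there are at most $2N$ of them.

Choose a maximal collection of occupied bad cells with no two in the same row or column. It has fewer than $\eta N$ members, and every occupied bad cell shares a row or a column with one of them. Thus the bad cells contain at most $2\eta NL$ matched pairs. Any other occupied cell contains at most $a(|I|+|J|)+\eta L$ matched pairs, where $I$ and $J$ are the shortest intervals containing its matched positions in the two words. The intervals $I$ of different cells are disjoint, and so are the intervals $J$. Allowing $2L$ for the suffixes, we find that the two codewords satisfy
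$$\ell\le(2a+4\eta)NL+2L<(2a+5\eta)n$$
for all large $n$.

Now draw $M=\lfloor e^N\rfloor$ independent codewords. The expected number of unordered pairs for which $\calB$ occurs is at most $M/2$. Removing one member of each such pair leaves, for some realization, at least $M/2$ words. They are distinct, and they satisfy (\ref{code}) with $\delta=1-2a-5\eta$. The rate tends to $1/L>0$. Letting $\eta\downarrow0$ and optimizing over $\mu$ gives $\delta^-(K)\ge1-\gamma_K$.

\medskip
\noindent{\bf The converse part.}
Let $R>0$, and suppose that for infinitely many $n$ there is a code $\calC_n\subseteq\calX^n$ that satisfies (\ref{code}) and has at least $e^{nR}$ words. We must show that $1-\delta\ge\gamma_K$. The idea of selecting codewords with matching statistics appears in \cite{Merhav15} and, for deletions, in \cite{GHL23}. The ergodic decomposition will play the role that a regularity argument plays in \cite{GHL23}.

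Extend each word $x\in\calX^n$ periodically to a two--sided sequence. Let $\mu_n$ be the law of a uniformly chosen codeword of $\calC_n$, shifted by an independent uniform element of $\{0,\ldots,n-1\}$. This measure is stationary. By compactness, we may pass to a subsequence along which $\mu_n$ converges weakly to a stationary measure $\bar\mu$. Let $\bar\mu=\int\mu_\theta\,\Lambda({\rm d}\theta)$ be its ergodic decomposition.

For positive integers $L$ and $D$ and a two--sided sequence $x$, write $x^{(i)}=x_{i+1}^{i+L}$, and let $q_{x,i}$ be the empirical distribution of the $D$ words $x^{(i+1)},\ldots,x^{(i+D)}$. For distributions $q$ and $q'$ on $\calX^L$, define the bilinear form
\begin{equation}
Q(q,q')=\frac1L\sum_{u,v\in\calX^L}q(u)q'(v)\,\ell(u,v)\in[0,1],
\end{equation}
and put $F_{L,D}(x)=Q(q_{x,0},q_{x,0})$. Under $\mu_\theta$, the distribution $q_{x,0}$ converges almost surely, as $D\to\infty$, to the $L$--dimensional marginal of $\mu_\theta$. By bounded convergence and (\ref{gamma}),
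\begin{equation}
\label{doublelimit}
\lim_{L\to\infty}\lim_{D\to\infty}\int F_{L,D}\dd\bar\mu=\int\gamma(\mu_\theta)\,\Lambda({\rm d}\theta)\ge\gamma_K.
\end{equation}

Fix $0<\epsilon<\gamma_K/3$. We choose three integers, in the following order. First, choose $L$ so that the inner limit in (\ref{doublelimit}) exceeds $\gamma_K-\epsilon$. Next, choose $B$ so that $K^L\ln(B+1)\le BR/2$. Finally, choose $D\ge2B/\epsilon$ so that $\int F_{L,D}\dd\bar\mu>\gamma_K-\epsilon$.

The function $F_{L,D}$ depends on finitely many coordinates, and so $\int F_{L,D}\dd\mu_n\ge\gamma_K-2\epsilon$ for all large $n$ in the subsequence. This integral is the average over $x\in\calC_n$ of
$$V(x)=\frac1n\sum_{i=0}^{n-1}Q(q_{x,i},q_{x,i}).$$
Since $V\le1$, at least $\epsilon e^{nR}$ codewords have $V(x)\ge\gamma_K-3\epsilon$.

Partition $\{0,\ldots,n-1\}$ into $\lceil n/B\rceil$ segments, each of length at most $B$. The {\it local type} of $x$ records, for every segment and every $u\in\calX^L$, the number of indices $i$ in that segment with $x^{(i)}=u$. The number of local types is at most
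$$(B+1)^{K^L\lceil n/B\rceil}\le e^{(n+B)R/2}.$$
For large $n$, there are therefore two distinct codewords $x$ and $y$ of the same local type with $V(x)\ge\gamma_K-3\epsilon$. Any $D$ cyclically consecutive indices consist of whole segments and at most $2B$ further indices. Hence the total variation distance between $q_{x,i}$ and $q_{y,i}$ is at most $2B/D\le\epsilon$ for every $i$, and
\begin{equation}
\label{cross}
\frac1n\sum_{i=0}^{n-1}Q(q_{x,i},q_{y,i})\ge V(x)-\epsilon\ge\gamma_K-4\epsilon.
\end{equation}

The left--hand side of (\ref{cross}) is the average, over $(j,j')\in\{1,\ldots,D\}^2$, of
\begin{equation}
\label{shifted}
\frac1{nL}\sum_{i=0}^{n-1}\ell\big(x^{(i+j)},y^{(i+j')}\big).
\end{equation}
Fix $(j,j')$. The indices $i>n-D-L$ contribute at most $(D+L)/n$ to (\ref{shifted}). For the other indices, neither word wraps around. As $i$ runs over one residue class modulo $L$, the words $x^{(i+j)}$ are consecutive disjoint subwords of $x_1^n$, and the words $y^{(i+j')}$ are consecutive disjoint subwords of $y_1^n$. By superadditivity, each of the $L$ classes contributes at most $\ell(x,y)$ to the sum. It follows that
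$$1-\delta>\frac{\ell(x,y)}{n}\ge\gamma_K-4\epsilon-\frac{D+L}{n}.$$
Letting $n\to\infty$ and then $\epsilon\downarrow0$ proves the converse part, and with it (\ref{formula}).

\medskip
\noindent{\bf The cubic inequality.}
Fix a source $\mu$, and let $a=\gamma(\mu)/2\le1/2$. Fix $L$, let $\nu$ be the law of $X_1^L$, and put
$$\epsilon_L=\frac{\E\,\Delta_a(X_1^L,Y_1^L)}{L}.$$

We begin by attaching a potential to each pair of words. Potentials of this kind are the usual dual objects in last--passage percolation; see, e.g., \cite{GRS16}. For $u,v\in\calX^L$ and $0\le i,j\le L$, define
\begin{equation}
\psi_{uv}(i,j)=\max_{0\le i'\le i,~0\le j'\le j}\big[a(i'+j')+\ell(u_{i'+1}^i,v_{j'+1}^j)\big].
\end{equation}
This function has the following properties:
\begin{enumerate}
\item $\psi_{uv}(i,j)=\psi_{vu}(j,i)$.
\item $a(i+j)\le\psi_{uv}(i,j)\le a(i+j)+\Delta_a(u,v)$.
\item Increasing $i$ or $j$ by one increases $\psi_{uv}$ by an amount in $[0,1]$.
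\item If $u_i=v_j$, then $\psi_{uv}(i,j)\ge\psi_{uv}(i-1,j-1)+1$.
\end{enumerate}
Property 1 is clear. Property 2 follows from the choice $(i',j')=(i,j)$ and from the definition of $\Delta_a$. In property 3, monotonicity is clear. For the upper bound, consider a maximizer $(i',j')$ for $\psi_{uv}(i+1,j)$. If $i'\le i$, then dropping the letter $u_{i+1}$ costs at most $1$. If $i'=i+1$, then the value is $a(i+1+j')\le a+\psi_{uv}(i,j)$. Property 4 follows by appending the common letter to the subsequence that attains $\psi_{uv}(i-1,j-1)$.

Cut each unit square $[i-1,i]\times[j-1,j]$ along the diagonal from $(i-1,j-1)$ to $(i,j)$, and extend $\psi_{uv}$ affinely to each of the two triangles. On either triangle, each partial derivative is one of the increments in property 3, and the two partial derivatives sum to $\psi_{uv}(i,j)-\psi_{uv}(i-1,j-1)$. Now rescale, by setting
$$\phi_{uv}(s,t)=\frac{\psi_{uv}(Ls,Lt)}{L},\qquad(s,t)\in[0,1]^2.$$
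Then $\phi_{uv}(s,t)=\phi_{vu}(t,s)$, both partial derivatives of $\phi_{uv}$ lie in $[0,1]$, and
\begin{equation}
\label{nearlinear}
a(s+t)\le\phi_{uv}(s,t)\le a(s+t)+\frac{\Delta_a(u,v)}{L}.
\end{equation}

Let $\Omega=\calX^L\times(0,1]$, equipped with the product of $\nu$ and Lebesgue measure. A point $\omega=(u,s)$ is a word with a marked position, and its {\it letter} is $u_{\lceil Ls\rceil}$. Let $\Omega_c$ be the set of points whose letter is $c$. By stationarity, $\Omega_c$ has mass $p_c$. For $\omega=(u,s)$ and $\omega'=(v,t)$, define, almost everywhere,
\begin{equation}
\Phi(\omega,\omega')=\frac{\partial\phi_{uv}}{\partial s}(s,t)\ge0.
\end{equation}
By symmetry, $\Phi(\omega',\omega)=\frac{\partial\phi_{uv}}{\partial t}(s,t)$. Property 4 therefore gives
\begin{equation}
\label{cover}
\Phi(\omega,\omega')+\Phi(\omega',\omega)\ge1\qquad\mbox{almost everywhere on }\Omega_c^2,~c\in\calX.
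\end{equation}
Integrating over $s$ and using (\ref{nearlinear}), we also obtain
\begin{equation}
\label{degree}
\int_\Omega\Phi(\omega,\omega')\dd\omega=\sum_u\nu(u)\big[\phi_{uv}(1,t)-\phi_{uv}(0,t)\big]\le a+\frac1L\sum_u\nu(u)\Delta_a(u,v).
\end{equation}

We now bound the quantity
$$\Theta=\int_{\Omega^3}\Phi(\omega_1,\omega_2)\Phi(\omega_2,\omega_3)\Phi(\omega_3,\omega_1)\dd\omega_1\dd\omega_2\dd\omega_3$$
from both sides. Write $\omega_1=(u,s)$, $\omega_2=(v,t)$ and $\omega_3=(w,r)$, and take $f=\phi_{uv}$, $g=\phi_{vw}$ and $h=\phi_{wu}$ in (\ref{jac}). Then
\begin{eqnarray*}
f_sg_th_r&=&\Phi(\omega_1,\omega_2)\Phi(\omega_2,\omega_3)\Phi(\omega_3,\omega_1),\\
f_tg_rh_s&=&\Phi(\omega_2,\omega_1)\Phi(\omega_3,\omega_2)\Phi(\omega_1,\omega_3).
\end{eqnarray*}
The two products differ only by a relabeling of the three points, so each of them integrates to $\Theta$ over $\Omega^3$. By Lemma \ref{jacobian} and (\ref{nearlinear}),
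\begin{equation}
\label{upper}
\Theta=\frac12\sum_{u,v,w}\nu(u)\nu(v)\nu(w)\,{\cal J}(\phi_{uv},\phi_{vw},\phi_{wu})\le a^3+9\epsilon_L.
\end{equation}

For the lower bound, define on $\Omega_c^2$
$$T_c(\omega,\omega')=\frac{\Phi(\omega,\omega')}{\Phi(\omega,\omega')+\Phi(\omega',\omega)}.$$
Then $T_c(\omega,\omega')+T_c(\omega',\omega)=1$, and $T_c\le\Phi$ by (\ref{cover}). The corresponding degree functions $d_c$ satisfy, by (\ref{degree}),
$$\sum_{c\in\calX}\int_{\Omega_c}[d_c(\omega)-a]_+\dd\omega\le\epsilon_L.$$
Since $p_c\le2a$ by (\ref{trivial}), Lemma \ref{tournament} applies to every $T_c$. The sets $\Omega_c^3$ are disjoint and $\Phi$ is non--negative, so
\begin{equation}
\label{lower}
\Theta\ge\sum_{c\in\calX}[p_c-a]_+^3-\frac32\epsilon_L.
\end{equation}
By Lemma \ref{excess}, $\epsilon_L\to0$ as $L\to\infty$. Thus (\ref{upper}) and (\ref{lower}) imply (\ref{cubic}).

Finally, the function $p\mapsto[p-a]_+^3$ is convex, and the average of the numbers $p_c$ is $1/K$. Hence (\ref{cubic}) gives $K[1/K-a]_+^3\le a^3$. It follows that $K^{1/3}(1/K-a)\le a$, or equivalently,
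$$\gamma(\mu)=2a\ge\frac{2}{K+K^{2/3}}.$$
Since $\mu$ was arbitrary, (\ref{bound}) follows from (\ref{formula}), and Theorem \ref{main} is proved. \hfill$\Box$

\section{Large Alphabets, Binary Codes and the Deletion Channel}

This section spells out the consequences of Theorem \ref{main} in the cases of greatest interest. The construction of \cite{BGH17} shows that $\delta^*(K)\ge1-2/(K+K^{1/2})$ for every $K\ge2$. Combining this with (\ref{bound}), we obtain the following.

\begin{corollary}
For every $K\ge2$,
\begin{equation}
\label{sandwich}
\frac{2}{K+K^{2/3}}\le1-\delta^*(K)\le\frac{2}{K+K^{1/2}}.
\end{equation}
In particular,
$$\lim_{K\to\infty}K\,[1-\delta^*(K)]=2,$$
and in the binary case,
$$0.4142<\frac{1}{1+2^{1/2}}\le\delta^*(2)\le\frac{1}{1+2^{1/3}}<0.4425.$$
\end{corollary}

For list decoding, the fraction of symbols that must survive is $1/K$ \cite{GHS20}. Over a large alphabet, unique decoding thus requires asymptotically twice as many surviving symbols. By Levenshtein's equivalence, (\ref{sandwich}) also holds for the total fraction of insertions and deletions. Some numerical values are listed below.

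\begin{center}
\begin{tabular}{r|ccc}
$K$ & achievable \cite{BGH17} & upper bound (\ref{bound}) & $1-1/K$\\ \hline
2 & 0.4142 & 0.4425 & 0.5000\\
3 & 0.5773 & 0.6064 & 0.6667\\
4 & 0.6666 & 0.6933 & 0.7500\\
8 & 0.8153 & 0.8334 & 0.8750\\
64 & 0.9722 & 0.9750 & 0.9844
\end{tabular}
\end{center}

The threshold also governs a zero--rate error exponent of the kind studied in \cite{Merhav15}. Consider the channel that deletes each symbol independently with probability $\beta$. Let $P_e(R,n)$ be the least average error probability of a code of length $n$ with $\lceil e^{nR}\rceil$ messages. Let $\calE_0^+$ and $\calE_0^-$ be the limits, as $R\downarrow0$, of the limit superior and the limit inferior of $-\frac1n\ln P_e(R,n)$, respectively. Write $\delta^*=\delta^*(K)$, and let $D(\cdot\|\cdot)$ denote the binary divergence.

\begin{corollary}
For $0<\beta<\delta^*$,
$$D(\delta^*\|\beta)\le\calE_0^-\le\calE_0^+\le\delta^*\ln\frac1\beta+(1-\delta^*)\ln\frac1{1-\beta}.$$
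Hence $\calE_0^\pm/\ln(1/\beta)\to\delta^*$ as $\beta\downarrow0$.
\end{corollary}

\noindent{\it Proof.}
For $\beta<\delta<\delta^*$, there are codes of positive rate, at all large lengths, that fail only if more than $\delta n$ symbols are deleted. This event has probability at most $e^{-nD(\delta\|\beta)}$. Letting $\delta\uparrow\delta^*$ gives the lower bound.

For the upper bound, let $\delta^*<\delta<1$ and $R>0$. In an optimal code, at least half of the messages have conditional error probability at most $2P_e(R,n)$. For large $n$, their number exceeds $M(n,\delta)$, so the codewords of two of them have a common subsequence of length $m=\lfloor(1-\delta)n\rfloor$. Each of the two produces this output with probability at least $\beta^{n-m}(1-\beta)^m$, and the decoder errs on it for at least one of them. Thus $2P_e(R,n)\ge\beta^{n-m}(1-\beta)^m$. Now let $n\to\infty$ and $\delta\downarrow\delta^*$. \hfill$\Box$

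\medskip
We close with two limitations of the method. First, above the bound (\ref{bound}), our argument shows only that $M(n,\delta)=e^{o(n)}$. The result of \cite{GHL23} gives a much smaller bound on the code size, in its narrower range of $\delta$.

Second, the two sides of (\ref{sandwich}) differ only in an exponent. The achievable value $a=1/(K+\sqrt K)$ solves $K(1/K-a)^2=a^2$. The codes of \cite{BGH17} would therefore be exactly optimal, for every $K$, if (\ref{cubic}) held with squares in place of cubes. We have not proved this. The direct analogue of our argument with two words gives no information, because the Jacobian determinant of $\phi_{uv}(s,t)$ and $\phi_{vu}(t,s)$ vanishes identically.

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

\noindent{\it Proof of Lemma \ref{excess}.}
Let $G(m,m')=\E\,\ell(X_1^m,Y_1^{m'})$. Since $X$ and $Y$ are independent, stationary and identically distributed, $G$ is symmetric and superadditive. Recalling that the limit in (\ref{gamma}) is a supremum, we get
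\begin{equation}
\label{sym}
2G(m,m')=G(m,m')+G(m',m)\le G(m+m',m+m')\le2a(m+m').
\end{equation}

Fix positive integers $m$ and $m'$, and let $Z_N=\ell(X_1^{mN},Y_1^{m'N})$. Apply Kingman's theorem to the map that shifts $X$ by $m$ and $Y$ by $m'$. It shows that $Z_N/N$ converges to a limit $Z$, almost surely and in $L^1$. Shifting $X$ alone, or $Y$ alone, by one position changes $Z_N$ by at most one. Hence $Z$ is invariant under each of these two shifts. By Fubini's theorem and the ergodicity of $\mu$, applied first to $X$ and then to $Y$, the limit $Z$ is almost surely constant. By (\ref{sym}), this constant is at most $a(m+m')$. Therefore,
\begin{equation}
\label{conc}
\E\big[Z_N-a(m+m')N\big]_+=o(N).
\end{equation}

Now fix a positive integer $k$, and let $N=\lceil L/k\rceil$. Divide $\{1,\ldots,kN\}$ into $k$ segments of length $N$, and call a non--empty union of consecutive segments a {\it grid interval}. Every subinterval of $\{1,\ldots,L\}$ lies in a grid interval that is longer by at most $2N$. Consequently,
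$$\Delta_a(X_1^L,Y_1^L)\le4aN+\sum_{I,J}\big[\ell(X_I,Y_J)-a(|I|+|J|)\big]_+,$$
where the sum is over the at most $k^4$ pairs of grid intervals. By stationarity, independence and (\ref{conc}), each term of the sum has expectation $o(N)$. Thus the limit superior of $\E\,\Delta_a(X_1^L,Y_1^L)/L$ is at most $4a/k$, and $k$ is arbitrary. \hfill$\Box$

\bigskip
\noindent{\it Proof of Lemma \ref{jacobian}.}
We first show that, for Lipschitz functions $f,g,h$ such that the partial derivatives of $g$ and $h$ are at most $1$ in absolute value,
\begin{equation}
\label{boundary}
|{\cal J}(f,g,h)|\le6\sup|f|.
\end{equation}
Suppose that the three functions are smooth. Since $f$ does not depend on $r$, $g$ does not depend on $s$, and $h$ does not depend on $t$, we have
$$f_sg_th_r+f_tg_rh_s=\frac{\partial}{\partial s}(fg_th_r)+\frac{\partial}{\partial t}(fg_rh_s)-\frac{\partial}{\partial r}(fg_th_s).$$
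Integrating over the cube leaves one integral over each of its six faces, and each of these is at most $\sup|f|$ in absolute value.

For Lipschitz functions, extend $f$, $g$ and $h$ to the plane by composing them with the nearest--point projection onto the square, and then mollify. This does not increase $\sup|f|$ or the bounds on the partial derivatives. The partial derivatives converge boundedly and almost everywhere on the square, so (\ref{boundary}) passes to the limit.

The form ${\cal J}$ is trilinear and invariant under cyclic permutations of its arguments. For $\lambda(s,t)=a(s+t)$, we have ${\cal J}(\lambda,\lambda,\lambda)=2a^3$. Hence
$${\cal J}(f,g,h)-2a^3={\cal J}(f-\lambda,g,h)+{\cal J}(g-\lambda,h,\lambda)+{\cal J}(h-\lambda,\lambda,\lambda),$$
and the lemma follows by applying (\ref{boundary}) to each term. \hfill$\Box$

\bigskip
\noindent{\it Proof of Lemma \ref{tournament}.}
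The claim is trivial if $p\le a$, so assume that $a<p\le2a$. Put $\rho=p-a$ and $b=a-\rho$, so that $0\le b<a$. Denote the triple integral by $\Theta_T$, and let $e=\int_S[d-a]_+$.

For every measurable $A\subseteq S$ of mass $\sigma$, we have $\int_{A^2}T=\sigma^2/2$. Therefore,
\begin{equation}
\label{landau}
\int_Sd=\frac{p^2}2\qquad\mbox{and}\qquad\int_Ad\ge\frac{\sigma^2}2.
\end{equation}
Abbreviate $T_{ij}=T(\omega_i,\omega_j)$. Reversing the triangle does not change its integral, so
\begin{eqnarray}
2\Theta_T&=&\int_{S^3}\big[T_{12}T_{23}T_{31}+(1-T_{12})(1-T_{23})(1-T_{31})\big]\nonumber\\
&=&p^3-3\int_{S^3}T_{12}+3\int_{S^3}T_{12}T_{23}\nonumber\\
&=&p^3-\frac32p^3+3\int_Sd\,(p-d)\ =\ p^3-3\int_Sd^2.\label{count}
\end{eqnarray}

It remains to bound $\int_Sd^2$ from above. For $\tau\ge0$, apply (\ref{landau}) to $A=\{d<\tau\}$ to get
$$\int_S[\tau-d]_+\le\tau\sigma-\frac{\sigma^2}2\le\frac{\tau^2}2.$$
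Since $d\ge0$, integration over $\tau\in[0,b]$ gives $\int_S[b-d]_+^2\le b^3/3$. Next, for every $d\in[0,1]$,
$$(b-d)(a-d)\le[b-d]_+^2+\rho\,[b-d]_+ +[d-a]_+.$$
Indeed, equality holds for $d\le b$, the left--hand side is non--positive for $b\le d\le a$, and it is at most $d-a$ for $d\ge a$. Integrating over $S$, and substituting $b=a-\rho$ and $p=a+\rho$, we obtain
\begin{eqnarray*}
\int_Sd^2&\le&(a+b)\frac{p^2}2-abp+\frac{b^3}3+\frac{\rho b^2}2+e\\
&=&\frac{a^3}3+a^2\rho+a\rho^2-\frac{\rho^3}3+e\ =\ \frac{p^3-2\rho^3}3+e.
\end{eqnarray*}
By (\ref{count}), this yields $\Theta_T\ge\rho^3-3e/2$, as claimed. \hfill$\Box$

\end{document}
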